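# Fractional parts of polynomials at primes and continued fractions in power series fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a polynomial of degree $k\ge2$ over $\mathbf F_q((t^{-1}))$ with irrational leading coefficient, and let $\varepsilon>0$. When the characteristic is large in terms of $k$ and $\varepsilon$, we show that $\|f(P)\|<|P|^{-k/(2k-1)+\varepsilon}$ for infinitely many monic irreducible polynomials $P$. The exponent thus exceeds $1/2$ in every degree. We obtain the optimal exponent $1-\varepsilon$ for almost every leading coefficient, and for an explicit class of leading coefficients, whatever the other coefficients are.

## 1. Introduction

For a real polynomial $f$ of degree $k$ with irrational leading coefficient, a classical problem asks for which $\theta$ the inequality
$$\|f(x)\|<x^{-\theta}\tag{1.1}$$
has infinitely many solutions in primes $x$. Every $\theta<1$ is expected to be admissible. The subject goes back to Vinogradov. For $k=1$ and $f(0)=0$, Matomäki [13] reached every $\theta<1/3$. For general polynomials the known exponents are of order $k^{-2}$, even when $x$ is allowed to be any integer; see Baker [2, 3] and Hu [10]. A first goal is therefore an exponent that does not decay with the degree. A second is to pass $1/2$, which is all that square-root cancellation in each Weyl sum would give.

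Over $\mathbf F_q[t]$, the Chevalley–Warning theorem gives the exponent $1/k$ when $f(0)=0$ and $x$ is unrestricted; see Spencer and Wooley [16] for results of this kind. Other polynomials were treated by Lê, Liu and Wooley [12] and by Yamagishi [17], again with exponents that decay with $k$. The linear case with prime arguments was studied by Baier and Molla [1] and by Molla [14]. For large $q$ and large characteristic, Sawin [15b] bounded the Weyl sums of $\alpha x^k$ with savings that do not decay with $k$. In this paper we reach both goals over $\mathbf F_q[t]$, with prime arguments, in large characteristic.

Let $q$ be a power of a prime $p$, and let $\Omega$ be an algebraic closure of $\mathbf F_q$. For a Laurent series $\xi$ in $t^{-1}$ over any extension of $\mathbf F_q$, put $|\xi|=q^{\deg\xi}$. We write $[\xi]_j$ for the coefficient of $t^{-j}$, and $\|\xi\|$ for the absolute value of the fractional part $\sum_{j\ge1}[\xi]_jt^{-j}$. A *prime* is a monic irreducible polynomial in $\mathbf F_q[t]$. For a polynomial $f$ over $\widehat K=\mathbf F_q((t^{-1}))$, set
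$$N_f(n,m)=\operatorname{Card}\{P\text{ prime}:\ \deg P=n,\ \|f(P)\|<q^{-m}\}.$$
In Theorems 1.1 to 1.3 we fix $k$, $\varepsilon$ and $q$ with
$$k\ge2,\qquad 0<\varepsilon<\frac1{4k},\qquad p\ge\frac{12k}{\varepsilon},\qquad q\ge(4k+9)^{300/\varepsilon}.\tag{1.2}$$
Given $k$ and $\varepsilon$, every finite field of sufficiently large characteristic qualifies.

**Theorem 1.1.** *Let $f$ be a polynomial of degree $k$ over $\widehat K$ whose leading coefficient is not in $\mathbf F_q(t)$. Then infinitely many primes $P$ satisfy*
$$\|f(P)\|<|P|^{-\frac{k}{2k-1}+\varepsilon}.$$

For most leading coefficients we get the expected exponent, in all large degrees and with the expected number of solutions.

**Theorem 1.2.** *There is a set $\mathcal E\subset\widehat K$ of Hausdorff dimension at most $1-\varepsilon/(4k+4)$, hence of Haar measure zero, with the following property. Let $\alpha\in\widehat K\setminus\mathcal E$ and $m=\lceil(1-\varepsilon)n\rceil$. Then*
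$$N_f(n,m)\sim q^{n-m}/n\qquad(n\to\infty),$$
*uniformly over all polynomials $f$ of degree $k$ with leading coefficient $\alpha$.*

Since the constant term is free, the values $f(P)$ with $\deg P=n$ meet every ball of radius $q^{-m}$ modulo $\mathbf F_q[t]$. There are fewer than $q^n$ such values, so the exponent $1$ cannot be exceeded.

**Theorem 1.3.** *Let $\alpha\in\widehat K$ be irrational, and suppose that $|\alpha-A/Q|\le|Q|^{-k-1}$ for infinitely many reduced fractions $A/Q$ with $Q$ squarefree. Then, for every polynomial $f$ of degree $k$ with leading coefficient $\alpha$, infinitely many primes $P$ satisfy $\|f(P)\|<|P|^{-1+\varepsilon}$.*

This applies, for instance, to $\alpha=\sum_{j\ge1}(t^{q^{j!}}-t)^{-1}$.

We do not obtain the exponent $1-\varepsilon$ for every irrational leading coefficient, and we do not treat small characteristic. An example at the end of Section 5 shows where the method stops.

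All three theorems come from one asymptotic formula, whose hypothesis involves only the leading coefficient.

**Theorem 1.4.** *Assume that $p>k\ge2$. Let $n,m,s$ be positive integers, put $\sigma=s+\lfloor kn/p\rfloor$, and suppose that $n/2<m<n-\sigma-1$. Let $\alpha\in\widehat K$ satisfy*
$$\|\alpha h^k\|\ge q^{-m-ks}\quad\text{for every nonzero }h\in\Omega[t]\text{ with }\deg h\le n-s.\tag{1.3}$$
*Then every polynomial $f$ of degree $k$ with leading coefficient $\alpha$ satisfies*
$$\bigl|\,nN_f(n,m)-q^{n-m}\bigr|\le(4k+9)^{11n}\,q^{(n-m+\sigma+1)/2}.$$

The proof uses no Weyl sums. We count points on a single variety, which parametrises the ordered roots of the solutions. Controlling such a count by the dimension of a singular locus is the method of Hooley and Katz [9]. Sawin [15a] applied it to varieties of ordered roots, to study arithmetic functions in short intervals. Our Lemma 2.3 is a relative of his tangent space computation for $\alpha x^k$ in [15b].

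Section 2 contains the Diophantine lemmas. In Section 3 we use them to determine the cohomology of the variety in high degrees. Theorem 1.4 is proved in Section 4, and the other theorems in Section 5.

## 2. Auxiliary lemmas on rational approximation in power series fields

The first lemma will be used to check (1.3).

**Lemma 2.1.** *Let $\alpha\in\widehat K$, let $A/Q\in\mathbf F_q(t)$ be a reduced fraction with $D=\deg Q\ge1$, and let $h\in\Omega[t]$ be nonzero. Then $\|\alpha h^k\|\ge q^{-D}$ in each of the following cases:*

1. *$A/Q$ is a convergent to $\alpha$, and $k\deg h<D$;*
2. *$Q$ is squarefree, $|\alpha-A/Q|\le|Q|^{-k-1}$, and $\deg h<D$.*

*Proof.* The polynomials $A$ and $Q$ remain coprime over $\Omega$. In both cases $Q$ does not divide $h^k$, so $\|Ah^k/Q\|\ge q^{-D}$. A convergent satisfies $|\alpha-A/Q|<q^{-2D}$. Hence $|h^k(\alpha-A/Q)|<q^{-D}$ in both cases, and the ultrametric inequality concludes the proof. ∎

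In the next two lemmas, $E$ is an algebraically closed field containing $\Omega$, and $x\in E[t]$ is a monic polynomial of degree at most $n$ such that
$$\|\alpha x^k\|<q^{-m}.$$
We denote by $y$ the polynomial part of $\alpha x^k$, and by $\nu(x)$ the number of distinct roots of $x$ at which $y$ does not vanish.

**Lemma 2.2.** *Suppose that there are $c_1,\dots,c_m\in E$, not all zero, such that*
$$\sum_{j=1}^mc_j\Bigl[\frac{\alpha x^k}{t-z}\Bigr]_j=0$$
*for every root $z$ of $x$. Then $\nu(x)<m$.*

*Proof.* Put $H=\sum_jc_jt^{j-1}$. The displayed sum equals $[H\alpha x^k/(t-z)]_1$. The series $H(\alpha x^k-y)/(t-z)$ has degree at most $-3$, so this coefficient equals
$$[Hy/(t-z)]_1=H(z)y(z).$$
Every root counted by $\nu(x)$ is therefore a root of $H$, which is nonzero and of degree less than $m$. ∎

We now show that such polynomials depend on few parameters. The reason is that $y/x^k$ is too close to $\alpha$ to be deformed, except through poles whose order is divisible by $p$.

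**Lemma 2.3.** *Assume (1.3) and $\nu(x)<m$. Then the coefficients of $x$ generate a field of transcendence degree at most $s-1+\lfloor kn/p\rfloor$ over $\Omega$.*

*Proof.* Put $R=y/x^k$, so that
$$\deg(\alpha-R)<-k\deg x-m.\tag{2.1}$$
Write $R=R_1/R_2$ in lowest terms, with $R_2=\prod_z(t-z)^{o_z}$, where $z$ runs over the finite poles of $R$. Let $L$ be the field generated over $\Omega$ by these poles and the coefficients of $R_1$.

Let $e_z$ be the multiplicity of $z$ as a root of $x$. We have $o_z=ke_z$ if $y(z)\ne0$, and $o_z\le ke_z-1$ otherwise. Therefore
$$\sum_z(o_z+1)\le k\deg x+\nu(x)<k\deg x+m.\tag{2.2}$$

Let $\delta$ be an $\Omega$-derivation of $L$, acting coefficientwise on $L((t^{-1}))$. Since $\delta\alpha=0$, inequality (2.1) gives $\deg\delta R<-k\deg x-m$. On the other hand, $\delta R$ is a rational function whose denominator divides $\prod_z(t-z)^{o_z+1}$. By (2.2), it must be zero.

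It follows that $R_2$ divides $\delta R_2$, which has smaller degree. Thus $\delta R_2=0$ and $\delta R_1=0$. From
$$0=\frac{\delta R_2}{R_2}=-\sum_z\frac{o_z\,\delta z}{t-z}$$
we get $\delta z=0$ whenever $p\nmid o_z$. So $\delta$ is determined by its values at the poles with $p\mid o_z$, and there are at most $kn/p$ of those. The transcendence degree of a finitely generated extension is at most the dimension of its space of derivations. Hence
$$\operatorname{trdeg}_\Omega L\le\lfloor kn/p\rfloor.$$

Put $h=\prod_z(t-z)^{\lceil o_z/k\rceil}\in L[t]$. Then $Rh^k$ is a polynomial, and $x=hu$ with $u\in E[t]$ monic. Suppose that $\deg u\ge s$. Then $\deg h\le n-s$, and (2.1) gives $\|\alpha h^k\|<q^{-m-ks}$. This is a system of homogeneous equations over $\mathbf F_q$ in the coefficients of $h$. By the Nullstellensatz it also has a nonzero solution over $\Omega$, contrary to (1.3).

Thus $\deg u\le s-1$, and the coefficients of $u$ add at most $s-1$ to the transcendence degree. ∎

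## 3. A geometric formulation

In this section and the next, the hypotheses of Theorem 1.4 are in force. We put $d=n-m$, so that $d>\sigma+1$, and we write $f(X)=\sum_{i=0}^k\alpha_iX^i$ with $\alpha_k=\alpha$.

We view $\mathbf P^n$ as the space of nonzero polynomials $x=x_0+\dots+x_nt^n$ up to scalars, and consider the forms of degree $k$
$$F_j(x)=\sum_{i=0}^kx_n^{k-i}\,[\alpha_ix^i]_j\qquad(1\le j\le m).$$
Their coefficients lie in $\mathbf F_q$. We have $F_j(x)=[f(x)]_j$ when $x_n=1$, and $F_j(x)=[\alpha x^k]_j$ when $x_n=0$.

Let $\varphi:(\mathbf P^1)^n\to\mathbf P^n$ be the finite morphism
$$\bigl((a_i:b_i)\bigr)_{i}\longmapsto\prod_{i=1}^n(b_it-a_i),$$
and put $z_i=a_i/b_i$. The inverse image of the hyperplane $x_n=0$ is the normal crossings divisor $\partial=\bigcup_i\{z_i=\infty\}$, with complement $\mathbf A^n$. Define
$$\overline W=\{F_1\circ\varphi=\dots=F_m\circ\varphi=0\},\qquad W=\overline W\cap\mathbf A^n.$$
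Thus $W$ consists of the ordered tuples of roots of the monic $x$ of degree $n$ with $\|f(x)\|<q^{-m}$.

For the rest of this section we work over $\Omega$. Call a point of $\overline W$ *transverse* if the differentials of the $m$ local equations of $\overline W$, together with those of the components of $\partial$ through the point, are linearly independent. This is an open condition. Let $B\subset\overline W$ be the closed set of points that are not transverse.

**Lemma 3.1.** *We have $\dim B\le\sigma$. Every irreducible component of $\overline W$ has dimension $d$.*

*Proof.* Let $z$ be a geometric generic point of a component of $B\cap\partial$, with values in an algebraically closed field $E$. Put $I=\{i:z_i\ne\infty\}$ and $x=\prod_{i\in I}(t-z_i)$.

On the stratum where exactly the coordinates outside $I$ are infinite, the equations of $\overline W$ are $[\alpha x^k]_j=0$ for $1\le j\le m$. Their partial derivatives are
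$$\frac{\partial}{\partial z_i}[\alpha x^k]_j=-k\Bigl[\frac{\alpha x^k}{t-z_i}\Bigr]_j\qquad(i\in I).$$
Since $z$ is not transverse and $p\nmid k$, Lemma 2.2 gives $\nu(x)<m$. The finite coordinates of $z$ are algebraic over the field generated by the coefficients of $x$. Lemma 2.3 therefore gives $\dim(B\cap\partial)\le\sigma-1$.

So the closed set $\varphi(B)\subset\mathbf P^n$ meets a hyperplane in dimension at most $\sigma-1$. Hence $\dim B=\dim\varphi(B)\le\sigma$.

Each component of $\overline W$ has dimension at least $d>\sigma$. It therefore contains a transverse point, at which $\overline W$ is smooth of dimension $d$. ∎

Cohomology is taken with coefficients in $\mathbf Q_\ell$, where $\ell\ne p$. Besides the basic formalism of étale cohomology, we use three results.

* **(a)** (Deligne's weak Lefschetz theorem; see the appendix of [11].) Let $X$ be smooth of pure dimension $e$, with a quasi-finite morphism to a projective space. If $X'$ is the inverse image of a general hyperplane, then $H^i(X)\to H^i(X')$ is bijective for $i<e-1$.
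* **(b)** The nearby cycles functor preserves ${}^pD^{\le0}$ [4, 4.4.2].
* **(c)** If $M\in{}^pD^{\le0}$ has proper support of dimension at most $e$, then its hypercohomology vanishes in degrees greater than $e$ [4, 4.2.4].

For a tuple $G=(G_1,\dots,G_l)$ of forms of degree $k$ on $\mathbf P^n$, let $W_G\subset\mathbf A^n$ be the common zero scheme of the $G_j\circ\varphi$.

**Lemma 3.2.** *For $G$ in a dense open subset of the space of $m$-tuples, $H^i_c(W_G)=0$ when $d<i<2d$, and $H^{2d}_c(W_G)$ has dimension one.*

*Proof.* We first check that $W_G$ is smooth of dimension $n-l$ for a general $l$-tuple, where $l\le m$. The points $z\in\mathbf A^n$ with exactly $\rho$ distinct coordinates form a set of dimension $\rho$. At such a point $d\varphi$ has rank $\rho$, because its image is spanned by the polynomials $\varphi(z)/(t-z_i)$.

The values and differentials of the $G_j$ at $\varphi(z)$ can be prescribed freely. Consider the tuples $G$ for which $z\in W_G$ and the Jacobian matrix at $z$ has rank less than $l$. They have codimension $l+(\rho-l+1)$ if $\rho\ge l$, and codimension $l$ if $\rho<l$. In both cases the codimension exceeds $\rho$. So a general tuple has no such point.

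Now choose $G_1,\dots,G_m$ successively in general position, and apply (a) each time to the composite of $\varphi$ with the Veronese embedding. For a Zariski dense set of tuples we get $H^i(W_G)\cong H^i(\mathbf A^n)$ for $i<d$. Poincaré duality gives the assertion for these tuples. By constructibility, it holds on a dense open set. ∎

**Proposition 3.3.** *We have $H^i_c(W)=0$ for $d+\sigma+1<i<2d$, and $H^{2d}_c(W)$ has dimension one.*

*Proof.* Choose a line in the space of $m$-tuples that passes through $F=(F_1,\dots,F_m)$ and meets the open set of Lemma 3.2. Let $S$ be its strict henselisation at $F$, with geometric generic point $\bar\eta$. We obtain a proper family $\overline{\mathcal W}\subset(\mathbf P^1)^n_S$ with special fibre $\overline W$.

Let $\iota:\mathcal W\to\overline{\mathcal W}$ be the inclusion of the complement of $\partial$, and put $\mathcal K=\iota_!\mathbf Q_\ell$. On $\overline W$ we have the triangle
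$$\mathcal K|_{\overline W}\longrightarrow R\Psi\mathcal K\longrightarrow R\Phi\mathcal K\longrightarrow.$$

At a transverse point, the family is smooth over $S$ and $\partial$ cuts out a relative normal crossings divisor. There $\mathcal K$ is resolved by constant sheaves on subschemes smooth over $S$, so $R\Phi\mathcal K$ vanishes. Thus $R\Phi\mathcal K$ is supported on $B$.

Both fibres of the family have dimension at most $d$, by Lemma 3.1 and semicontinuity. So the restriction of $\mathcal K[d]$ to either fibre lies in ${}^pD^{\le0}$. By (b) and the triangle, $R\Phi\mathcal K[d]$ also lies in ${}^pD^{\le0}$. Lemma 3.1 and (c) now give
$$H^i(\overline W,R\Phi\mathcal K)=0\qquad(i>d+\sigma).$$
By proper base change and the long exact sequence, $H^i_c(W)\cong H^i_c(\mathcal W_{\bar\eta})$ for $i>d+\sigma+1$. Since $2d>d+\sigma+1$, Lemma 3.2 completes the proof. ∎

## 4. An asymptotic formula for $N_f(n,m)$

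For $r\ge1$, let $\mathcal X_r$ be the set of monic $x\in\mathbf F_{q^r}[t]$ of degree $n$ with $F_1(x)=\dots=F_m(x)=0$. Put
$$T_r=\sum_{x\in\mathcal X_r}\Lambda(x).$$
Here $\Lambda(x)=\deg P$ if $x$ is a power of a monic irreducible $P\in\mathbf F_{q^r}[t]$, and $\Lambda(x)=0$ otherwise.

As $\varphi$ has degree $n!$, a direct bound for the Betti numbers of $W$ would be too weak for fixed $q$. We avoid it by expressing $T_r$ a second time, through varieties defined by equations of small degree. We use two more known results.

* **(d)** (Bombieri [5].) If an affine variety over $\mathbf F_q$ is defined by $M$ equations of degree at most $k$ in $N$ variables, then its zeta function has at most $(4k+9)^{N+M}$ zeros and poles, counted with multiplicity.
* **(e)** (Bézout's inequality and its consequences; see [8, 6].) The components of a subset of $\mathbf A^N$ defined by $M$ equations of degree at most $\Delta$ have total degree at most $\Delta^{\min(N,M)}$. Taking the closure of a linear projection does not increase the degree. An irreducible affine variety of dimension $e$ and degree $\delta$ has at most $\delta q^e$ points with coordinates in $\mathbf F_q$.

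**Lemma 4.1.** *There are nonzero complex numbers $\gamma_i$ and integers $c_i$ such that $T_r-q^{rd}=\sum_ic_i\gamma_i^r$ for all $r\ge1$, and $\sum_i|c_i|\le(4k+9)^{10n}$.*

*Proof.* Let $\mu$ be the Möbius function of $\mathbf F_{q^r}[t]$. We have $\Lambda(x)=\sum_{x=ab}\mu(a)\deg b$, the sum being over monic factorisations.

Let $a$ be monic of degree $e\ge1$. For $c\in\{0,1\}$, let $U_c(a)$ be the number of $u\in\mathbf F_{q^r}[t]$ that are coprime to $a$, have degree less than $e$, and have $c$ as their coefficient of $t^{e-1}$. We claim that
$$\mu(a)=U_0(a)-U_1(a).$$
This is a form of the usual evaluation of Ramanujan's sum. To see it, detect coprimality by summing $\mu(a')$ over the common monic divisors $a'$ of $a$ and $u$. If $a'\ne a$, the coefficient of $t^{e-1}$ is equidistributed among the multiples of $a'$ of degree less than $e$, so $a'$ contributes nothing to the difference. If $a'=a$, the only such multiple is $u=0$, and the contribution is $\mu(a)$.

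A polynomial $u$ of degree less than $e$ is coprime to $a$ exactly when $uv-aw=1$ for some $v,w$ of degree less than $e$. The pair $(v,w)$ is then unique.

For $1\le e<n$, let $V_{e,c}$ be the variety of tuples $(x,a,b,u,v,w)$, with $x,a,b$ monic of degrees $n,e,n-e$ and $u,v,w$ of degree less than $e$, such that
$$F_1(x)=\dots=F_m(x)=0,\qquad x=ab,\qquad uv-aw=1,\qquad u_{e-1}=c.$$
We have shown that
$$T_r=n\operatorname{Card}\mathcal X_r+\sum_{e=1}^{n-1}(n-e)\bigl(\operatorname{Card}V_{e,0}(\mathbf F_{q^r})-\operatorname{Card}V_{e,1}(\mathbf F_{q^r})\bigr).$$
Each variety here is defined by at most $4n$ equations of degree at most $k$ in at most $5n$ variables. By (d), we obtain the required expression with
$$\sum_i|c_i|\le1+n^2(4k+9)^{9n}\le(4k+9)^{10n}.\qquad∎$$

*Proof of Theorem 1.4.* For monic $x\in\mathbf F_{q^r}[t]$ of degree $n$, the number of $z\in\mathbf F_{q^{rn}}$ with characteristic polynomial $x$ over $\mathbf F_{q^r}$ is $\Lambda(x)$. So $T_r$ counts the points of $W$ of the form
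$$(z,z^{q^r},\dots,z^{q^{r(n-1)}}),\qquad z\in\mathbf F_{q^{rn}}.$$
These are the rational points of the twist of $W$ over $\mathbf F_{q^r}$ by a cyclic permutation of the coordinates. This twist is isomorphic to $W$ over $\Omega$. The trace formula, Deligne's bound on weights [7] and Proposition 3.3 give
$$T_r-q^{rd}=O\bigl(q^{r(d+\sigma+1)/2}\bigr),$$
with an implied constant independent of $r$.

In Lemma 4.1 we may take the $\gamma_i$ distinct and the $c_i$ nonzero. The series $\sum_r(T_r-q^{rd})Z^r$ then has a pole at each $\gamma_i^{-1}$, and it converges for $|Z|<q^{-(d+\sigma+1)/2}$. Hence $|\gamma_i|\le q^{(d+\sigma+1)/2}$ for all $i$. Taking $r=1$, we get
$$|T_1-q^d|\le(4k+9)^{10n}q^{(d+\sigma+1)/2}.\tag{4.1}$$

It remains to remove the proper prime powers. Let $j\ge2$ divide $n$, and let $Y_j$ be the variety of monic $b$ of degree $n/j$ with $F_1(b^j)=\dots=F_m(b^j)=0$.

A point of $W$ lying above such a $b^j$ has at most $n/2<m$ distinct coordinates. So $d\varphi$ has rank less than $m$ there, and the point belongs to $B$. The map $b\mapsto b^j$ is injective on monic polynomials, so $\dim Y_j\le\sigma$. By (e),
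$$\operatorname{Card}Y_j(\mathbf F_q)\le(kj)^{n/j}q^\sigma\le(2k)^nq^\sigma.$$
Consequently
$$0\le T_1-nN_f(n,m)\le n^2(2k)^nq^\sigma.$$
Since $\sigma<d$, this estimate and (4.1) prove the theorem. ∎

## 5. Choice of the parameters and limits of the method

From now on we assume (1.2).

**Corollary 5.1.** *Let $n$ be large in terms of $\varepsilon$. Let $m>n/2$ and $s\ge1$ satisfy $n-m-s\ge\varepsilon n/6$, and suppose that (1.3) holds. Then every polynomial $f$ of degree $k$ with leading coefficient $\alpha$ satisfies*
$$\bigl|nq^{m-n}N_f(n,m)-1\bigr|\le q^{1/2}(4k+9)^{-n}.$$

*Proof.* We have $kn/p\le\varepsilon n/12$, so $n-m-\sigma\ge\varepsilon n/12>1$. By Theorem 1.4, the left-hand side is at most $q^{1/2}(4k+9)^{11n}q^{-\varepsilon n/24}$. By (1.2), $q^{\varepsilon/24}\ge(4k+9)^{12}$. ∎

*Proof of Theorem 1.1.* The leading coefficient $\alpha$ is irrational, so it has convergents whose denominators have arbitrarily large degree $D$. For such a $D$, put $\eta=\varepsilon/3$ and
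$$g=\lceil D/k\rceil-1,\qquad m=\lfloor(1-\eta)g\rfloor,\qquad s=\lceil(D-m)/k\rceil,\qquad n=g+s.$$
Then $k(n-s)<D\le m+ks$, so (1.3) follows from Lemma 2.1 (1).

As $D\to\infty$, the ratio $n/g$ tends to $(2k-1+\eta)/k<2$. For large $D$ we therefore have
$$n-m-s=g-m\ge\eta g\ge\varepsilon n/6.$$
Moreover,
$$\frac mn\longrightarrow\frac{k(1-\eta)}{2k-1+\eta}\ge\frac k{2k-1}-2\eta>\frac k{2k-1}-\varepsilon>\frac12.$$
By Corollary 5.1, for each large $D$ there is a prime $P$ of degree $n$ with $\|f(P)\|<q^{-m}<|P|^{-k/(2k-1)+\varepsilon}$. ∎

In the next two proofs we take
$$m=\lceil(1-\varepsilon)n\rceil,\qquad s=\lfloor\varepsilon n/2\rfloor.\tag{5.1}$$
For large $n$ these satisfy the numerical hypotheses of Corollary 5.1.

*Proof of Theorem 1.2.* Let $\mathcal E_n$ be the set of $\alpha\in\widehat K$ for which (1.3) fails with the parameters (5.1). Let $\mathcal E$ be the set of $\alpha$ lying in infinitely many $\mathcal E_n$. For $\alpha\notin\mathcal E$, Corollary 5.1 gives the asymptotic formula.

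It remains to bound the dimension of $\mathcal E$. These sets are invariant under translation by $\mathbf F_q[t]$, so we may assume that $|\alpha|<1$. Put $M=m+ks$ and $N=kn+m$. Then
$$M\le2n,\qquad N\le(k+1)n,\qquad n-s-M\le3-\varepsilon n/2.$$
Membership of $\mathcal E_n$ depends only on the coefficients $[\alpha]_1,\dots,[\alpha]_N$.

Fix $e\le n-s$. Consider the pairs formed by these $N$ coefficients and a monic $h$ of degree $e$, subject to
$$[\alpha h^k]_1=\dots=[\alpha h^k]_M=0.$$
The $j$-th equation expresses $[\alpha]_{ke+j}$ in terms of $h$ and the earlier coefficients. So these pairs form an irreducible variety of dimension $e+N-M$, and its degree is at most $(k+1)^M$. By (e), the closure of its projection to $\mathbf A^N$ has at most $(k+1)^Mq^{e+N-M}$ points over $\mathbf F_q$.

Summing over $e$, we see that $\mathcal E_n$ accounts for at most
$$2(k+1)^{2n}q^{N+3-\varepsilon n/2}\le2q^{N+3-\varepsilon n/4}$$
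choices of the first $N$ coefficients. It is therefore covered by at most $2q^{3+(k+1-\varepsilon/4)n}$ balls of radius $q^{-(k+1)n}$. The Hausdorff–Cantelli lemma gives $\dim_H\mathcal E\le1-\varepsilon/(4k+4)$. ∎

*Proof of Theorem 1.3.* Take one of the given fractions, with $D=\deg Q$ large. The function $n\mapsto n-\lfloor\varepsilon n/2\rfloor$ takes every positive integer value. So we can choose $n$ such that the parameters (5.1) satisfy $n-s=D-1$. For large $D$ we have $m+ks\ge n-2\ge D$. Lemma 2.1 (2) now gives (1.3), and Corollary 5.1 gives a prime $P$ of degree $n$ with $\|f(P)\|<q^{-m}\le|P|^{-1+\varepsilon}$. ∎

Finally, Theorem 1.4 alone cannot improve the exponent of Theorem 1.1. Take $\alpha=\sum_{j\ge1}t^{-k\cdot j!}$, and suppose that $n,m,s$ satisfy the hypotheses of Theorem 1.4. Define $j$ by $j!\le n-s<(j+1)!$. Applying (1.3) to $h=t^{j!}$ gives
$$m+ks\ge k\bigl((j+1)!-j!\bigr)\ge(1-o(1))\,k(n-s)\qquad(n\to\infty).$$
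Since $s<n-m$, this forces $m\le\bigl(\frac k{2k-1}+o(1)\bigr)n$. Whether the exponent $1-\varepsilon$ holds for all polynomials with this leading coefficient is left open.
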